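\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\al{\alpha}
\def\be{\beta}
\def\ep{\varepsilon}
\def\la{\lambda}
\def\rh{\varrho}
\def\De{\Delta}
\def\Ga{\Gamma}
\def\La{\Lambda}

\title[On the singularity of the free energy]
{On the singularity of the free energy\\ in the Potts and Widom--Rowlinson models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Droplet theory predicts that the free energy cannot be continued analytically through a first order phase transition. We prove this for the planar Potts and random-cluster models with any $q>4$, for large $q$ in all dimensions $d\ge2$, and for the Widom--Rowlinson fluid at low temperature. In each case the Taylor series at the transition has Gevrey order exactly $d/(d-1)$, and it is not realized in any quasianalytic ultradifferentiable class.
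\end{abstract}

\maketitle

\section{Introduction}

A theorem of Isakov \cite{Isakov84} asserts that, at sufficiently low temperature, the free energy of the Ising model on $\Z^d$, $d\ge2$, has no analytic continuation through zero magnetic field: its one-sided derivatives of order $n$ grow like $n!^{d/(d-1)}$, up to exponential factors. This is an instance of a general prediction which goes back to Mayer \cite{Mayer} and to the droplet theories of Andreev \cite{Andreev}, Fisher \cite{Fisher}, and Langer \cite{Langer}. It says that, for short range forces, neither branch of the free energy continues analytically through a \emph{first order} transition, i.e., a point where the first derivative jumps. Metastable states then cannot be obtained by continuation, as they are in the theory of van der Waals.

Following \cite{Isakov87}, Friedli and Pfister proved the prediction for finite range lattice models with two periodic ground states and a Peierls condition \cite{FP1}, and for Kac potentials \cite{FP2}. These proofs require low temperature. They rest on convergent contour expansions and on a precise analysis of the isoperimetric problem for contours.

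Two standard examples lie outside this framework. The first is the transition of the $q$-state Potts model, which is driven by the temperature. In the plane it is of first order for all $q>4$, by Duminil-Copin, Gagnebin, Harel, Manolescu, and Tassion \cite{DGHMT}. A droplet singularity was proposed there on the basis of series expansions \cite{BLM}, \cite{MM}, while the rigorous results on analyticity \cite{Ott}, \cite{DG} concern temperatures away from the transition. To our knowledge the singularity has not been established for any $q$. The method of \cite{FP1} may well adapt to very large $q$, but no contour expansion is known to converge for, say, $q=5$. The second example is the condensation of a fluid in the continuum, the subject of Mayer's work, for which we know of no such result either.

In this paper we solve the problem for the planar Potts model in the whole range $q>4$, and for $d\ge3$ and large $q$. We show that the free energy $\psi$, as a function of the inverse temperature, satisfies
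\begin{equation}\label{intro}
0<\limsup_{n\to\infty}\Big(\frac{|\psi^{(n)}(\be_c\pm)|}{n!^{d/(d-1)}}\Big)^{1/n}<\infty
\end{equation}
on both sides of the transition point $\be_c$; see Theorem \ref{potts}. The same holds for the pressure of the Widom--Rowlinson vapour at its condensation point, at low temperature (Theorem \ref{WR}). In addition we find all Denjoy--Carleman classes in which these Taylor series are realized by a one-sided germ. None of them is quasianalytic, so there is no quasianalytic continuation either. Both results come from a statement on general attractive gases (Theorem \ref{main}), which involves no small parameter and no hypothesis on the condensed phase. For arbitrary $d\ge2$ and $q\ge1$ we prove that the high temperature branch of $\psi$ has no analytic continuation whenever the transition is of first order and the disordered phase has a finite correlation length at $\be_c$ (Theorem \ref{general}). Unlike Isakov, we do not obtain a lower bound for every large $n$, but only for a sequence of orders with bounded ratios.

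Our use of positivity resembles an idea of Rainer and Schindl \cite{RS}: positivity of a jet is an obstruction for all quasianalytic classes at once. By theorems of Bang \cite{Bang} and Bernstein \cite{Bernstein}, a positive sequence is the jet of a quasianalytic germ only if it is the jet of an analytic germ. For non-interacting droplets, and in the work of Kunz and Souillard on percolation \cite{KS}, the relevant jet is a moment sequence and hence positive. The jet of the true pressure $f$ has no evident sign, because droplets exclude each other. We therefore construct a positive jet from it, which is essentially that of
\[
\exp\big(V(f-f_{\rm small})+H\big).
\]
Here $V$ is a volume, polynomial in the order of the derivative under study, $f_{\rm small}$ is the pressure of the gas without large droplets, and $H$ is an explicit analytic function. By positivity a single droplet bounds this jet from below, and no sharp isoperimetric constant is needed. Since we want estimates, we use two elementary lemmas of finite order.

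Two ingredients are borrowed. Suppressing large droplets is a standard device in Pirogov--Sinai theory \cite{Zahradnik} and in \cite{Isakov84}, and Lemma \ref{zerofree} adapts the induction by which Dobrushin and Shlosman \cite{DS} pass from mixing to analyticity.

\section{Weight sequences and positive jets}

\subsection{Weight sequences}

We use the terminology of \cite{RS}. A \emph{weight sequence} is a log-convex sequence $M=(M_n)$ with $1=M_0\le M_1$ and $\liminf (M_n/n!)^{1/n}>0$; then $M_n^{1/n}$ is non-decreasing. The space $\La^{\{M\}}$ consists of the sequences with $|a_n|\le C^{n+1}M_n$ for some $C$. The class $\cE^{\{M\}}_0$ consists of the smooth germs at $0\in\R$ whose derivatives obey such bounds uniformly near $0$. The Borel mapping $j^\infty u=(u^{(n)}(0))_n$ sends $\cE^{\{M\}}_0$ into $\La^{\{M\}}$. It is injective if and only if $\sum M_n^{-1/n}=\infty$, in which case $M$ is called \emph{quasianalytic}.

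\subsection{Two lemmas on Taylor coefficients}

We write $[u]_j$ for the coefficient of $z^j$ in a power series $u$.

\begin{lemma}\label{positive}
Let $g$ be a real power series with $g(0)=0$ such that $F=e^g$ has non-negative coefficients. If $B>0$, $n\ge1$, and $[F]_n\ge(6B)^n$, then $[g]_j>nB^j$ for some $1\le j\le n$.
\end{lemma}

\begin{proof}
Suppose not, and let $\tilde F(z)=\exp(nBz/(1-Bz))$. Since
\[
i[F]_i=\sum_{j=1}^i j\,[g]_j\,[F]_{i-j}
\]
and $[F]_{i-j}\ge0$, induction gives $[F]_i\le[\tilde F]_i$ for $i\le n$. But $[\tilde F]_n\le(2B)^n\tilde F(\frac1{2B})=(2eB)^n<(6B)^n$.
\end{proof}

The second lemma carries smallness from an interval to the jet at its endpoint.

\begin{lemma}\label{small}
There is an absolute constant $\gamma\in(0,1)$ with the following property. If $u$ is holomorphic in $|z|<r$, $|u|\le1$, and $|u|\le\eta$ on $(-r,0]$, then $|[u]_j|\le(2/r)^j\eta^\gamma$ for all $j$.
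\end{lemma}

\begin{proof}
We may assume $\eta<1$. In the disk slit along $(-r,0]$, the harmonic measure of the slit is at least some $\gamma>0$ on $|z|\le r/2$. There $|u|\le\eta^\gamma$ by the two-constants theorem. Now apply Cauchy's estimates.
\end{proof}

\section{Attractive gases and their truncations}

Throughout, $d\ge2$ and $\al=(d-1)/d$. The letters $c,C$ denote positive constants which depend only on the model and may change from line to line.

\subsection{Attractive gases}

Let $X$ be either a non-empty, locally finite, $\Z^d$-invariant subset of $\R^d$, or $\R^d$ itself. In the first case we fix a symmetric $\Z^d$-invariant adjacency relation on $X$ such that adjacent points have distance at most $1$ in the maximum norm. In the second case two points are adjacent if their Euclidean distance is at most $1$.

A \emph{configuration} is a finite set $A\subseteq X$ of particles, and its \emph{clusters} are its connected components. By $\overline A$ we mean $A$ together with all points adjacent to it. A \emph{cell} is a set $Q=X\cap(x+[0,1)^d)$ with $x\in\Z^d$, and we put $Q^t=X\cap(x+[-t,t+1)^d)$. Let $A_Q$ be the union of the clusters which meet $Q$. The number of these clusters is at most $C$.

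An \emph{attractive gas} is given by a positive $\Z^d$-invariant Borel function $w$ on configurations, with $w(\emptyset)=1$, such that
\begin{align}
&w(A)\text{ is the product of the weights of the clusters of }A,\label{W1}\\
&w(A\cup\{x\})/w(A),\ x\notin A,\text{ is bounded and non-decreasing in }A.\label{W2}
\end{align}
For a bounded Borel set $D\subseteq X$ let
\[
Z_D(h)=\int_{A\subseteq D}w(A)\,e^{h|A|}\,dA.
\]
Here $dA$ stands for summation over subsets in the first case and for $\sum_m\frac1{m!}dx_1\cdots dx_m$ in the second. For real $h$ let $\mu_{D,h}$ be the corresponding probability measure. Expectations are written with square brackets. We need three standard facts.

\smallskip
(i) By \eqref{W2}, $Z_{D\setminus Q}(h)\le Z_D(h)\le CZ_{D\setminus Q}(h)$ for $h\le1$. Emptying the cells along the faces of cubes and using \eqref{W1}, one finds that the \emph{pressure} $f(h)=\lim_b b^{-d}\log Z_{\Ga_b}(h)$ exists, where $\Ga_b=X\cap[0,b)^d$. It is convex, and
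\begin{equation}\label{surface}
|\log Z_{\Ga_b}(h)-b^df(h)|\le Cb^{d-1},\qquad h\le1 .
\end{equation}

(ii) By \eqref{W1}, given the union $B$ of the clusters which meet a fixed set $S$, the configuration $A\setminus B$ has the law $\mu_{D\setminus(S\cup\overline B),h}$.

(iii) By \eqref{W2}, $\mu_{D,h}$ satisfies the FKG inequality and is stochastically increasing in $D$ and $h$. In the continuum it is dominated by a Poisson process of intensity $Ce^h$. See \cite[Chapter 2]{Grimmett} and \cite{GK}. In particular $\mu_{D,h}[|A\cap Q|^2]\le C$ for $h\le1$.

\smallskip
We set
\[
\delta(h)=\sup_D\mu_{D,h}[|A\cap Q|],\qquad
\pi_h(t)=\sup_D\mu_{D,h}(|A_Q|>t),\qquad
\ep_h(t)=t^d\pi_h(t)^{1/2}.
\]
These quantities do not depend on $Q$ and are non-decreasing in $h$. By (iii), $b^{-d}\mu_{\Ga_b,h}[|A|]\to\delta(h)$, so $f$ is a primitive of $\delta$. As a supremum of continuous non-decreasing functions, $\delta$ is left continuous. Hence $\delta(h)=f'(h-)$.

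We say that the gas \emph{condenses at $0$} if
\[
\ell:=f'(0+)-f'(0-)>0.
\]
We shall consider two conditions on the vapour, the second stronger than the first:
\begin{align}
\pi_0(t)&=O(t^{-N})\quad\text{for every }N,\tag{R}\label{R}\\
\pi_0(t)&\le C\exp(-ct^\al).\tag{P}\label{P}
\end{align}
Condition \eqref{R} is assumed from now until the end of Section \ref{sec:cond}.

Let $\phi$ be either $|A\cap Q|$ or the indicator function of $A\cap Q\ne\emptyset$. For $D_0\subseteq D$ and $h\le0$ we have
\begin{equation}\label{sandwich}
0\le\mu_{D,h}[\phi]-\mu_{D_0,h}[\phi]\le C\,\mu_{D,h}(A_Q\not\subseteq D_0)^{1/2}.
\end{equation}
Indeed, condition on the clusters which meet $D\setminus D_0$. If none of them meets $Q$, the conditional expectation of $\phi$ is at most $\mu_{D_0,h}[\phi]$, by (ii) and (iii). On the complementary event use the Cauchy--Schwarz inequality.

\subsection{Truncated gases}

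Let $t\ge1$ and $L\ge10t$ be integers and let $\T=X/L\Z^d$. A cluster in $\T$ with at most $t$ particles lifts to $X$, so its weight is defined. For $D\subseteq\T$ we define $Z^t_D(h)$ and the probability measure $\nu^t_{D,h}$ as above, using \eqref{W1}, but we admit only configurations in which every cluster has at most $t$ particles. The first inequalities in (i) and property (ii) remain valid. A cell now contains at most $Ct$ particles.

\begin{lemma}\label{local}
Let $h\le0$ and $\nu=\nu^t_{D,h}$. Let $Q$ be a cell and let $\cF$ be the $\sigma$-algebra generated by the clusters not contained in $Q^{2t}$. Then $\nu(|A_Q|>m)\le\pi_h(m)$ for all $m$, and
\[
\big|\nu[\phi\mid\cF]-\mu_{D\cap Q^t,h}[\phi]\big|\le C\ep_h(t).
\]
\end{lemma}

\begin{proof}
The clusters which generate $\cF$, and the points adjacent to them, avoid $Q^t$. So, given $\cF$, the other particles have the law $\nu^t_{D',h}$ for a set $D'$ with $D\cap Q^t\subseteq D'\subseteq D\cap Q^{2t}$. We regard $D'$ as a subset of $X$. Then $\nu^t_{D',h}$ is $\mu_{D',h}$ conditioned on a decreasing event whose complement has probability at most $Ct^d\pi_h(t)$. By the FKG inequality it is stochastically smaller than $\mu_{D',h}$, which gives the first assertion. With the Cauchy--Schwarz inequality we also get
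\[
0\le\mu_{D',h}[\phi]-\nu^t_{D',h}[\phi]\le C\ep_h(t).
\]
The second assertion now follows from \eqref{sandwich}, since $A_Q\not\subseteq Q^t$ implies $|A_Q|>t$.
\end{proof}

For a fixed base point $h\le0$ and complex $z$ we put
\[
Y^t_D(z)=Z^t_D(h+z)/Z^t_D(h)=\nu^t_{D,h}[e^{z|A|}].
\]
Logarithms of such functions are normalized to vanish at $z=0$.

\begin{lemma}\label{zerofree}
For all sufficiently large $t$, all $h\le0$, and all $D\subseteq\T$, the function $Y^t_D$ has no zeros in the disk $|z|\le t^{-3d}$. If $D_1\subseteq D_2$ and $D_2\setminus D_1$ meets at most $m$ cells, then $|\log Y^t_{D_2}-\log Y^t_{D_1}|\le m$ in this disk.
\end{lemma}

\begin{proof}
We omit the superscript $t$ and put $\theta=\frac14(9t)^{-d}$. We prove, by induction on the number of cells which meet $D$, that in the disk
\begin{equation}\label{ind}
Y_D\ne0\quad\text{and}\quad|Y_D/Y_{D\setminus Q}-1|\le\theta\quad\text{for all cells }Q.
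\end{equation}
If \eqref{ind} holds for all subsets of $D_2$, then removing the $m$ cells one at a time from both $D_1$ and $D_2$ gives
\begin{equation}\label{ind2}
|\log Y_{D_2}-\log Y_{D_1}|\le4\theta m .
\end{equation}
So \eqref{ind} implies the lemma.

For the induction step we may assume that $Q$ meets $D$. Let $\nu$ and $\cF$ be as in Lemma \ref{local}, and let $\xi$ be the indicator function of $A\cap Q=\emptyset$ divided by its $\nu$-probability. By (i) and Lemma \ref{local}, $\xi\le C$ and $|\nu[\xi\mid\cF]-1|\le C\ep_0(t)$.

Let $B$ be the union of the clusters which meet $Q^{2t+1}$, and $S=Q^{2t+1}\cup\overline B$. Then $S\subseteq Q^{4t}$ and $|B|\le Ct^{d+1}$. The set $S$ is $\cF$-measurable, because a cluster contained in $Q^{2t}$ contributes nothing outside $Q^{2t+1}$. Put $T=Y_{D\setminus S}/Y_{D\setminus Q}$. The induction hypothesis and \eqref{ind2} give $|T|\le e$. Since $Y_{D\setminus Q}=\nu[\xi e^{z|A|}]$, property (ii) yields
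\begin{align*}
1-\frac{Y_D}{Y_{D\setminus Q}}&=\nu\big[(\xi-1)e^{z|B|}T\big]\\
&=\nu\big[(\xi-1)(e^{z|B|}-1)T\big]+\nu\big[(\nu[\xi\mid\cF]-1)T\big].
\end{align*}
The modulus of the right-hand side is at most $Ct^{1-2d}+C\ep_0(t)$. As $d\ge2$, this is less than $\theta$ for large $t$, by \eqref{R}.
\end{proof}

\subsection{Approximation of the pressure}

Let $P_t(h)=L^{-d}\log Z^t_\T(h)$, where $L=10t$. We call a non-increasing sequence $r_t\in(0,1]$ \emph{admissible} if, for all large $t$ and all $h\le0$, the function $P_t(h+z)-P_t(h)$ is holomorphic and bounded by $2$ in $|z|<r_t$. By Lemma \ref{zerofree}, $r_t=t^{-3d}$ is admissible.

\begin{lemma}\label{approx}
The restriction of $f$ to $(-\infty,0]$ is smooth. If $(r_t)$ is admissible, $K$ is large, $h\le0$, and $j\ge1$, then
\[
\frac{|f^{(j)}(h)-P_K^{(j)}(h)|}{j!}\le C\sum_{t\ge K}\Big(\frac2{r_{t+1}}\Big)^j\ep_h(t)^\gamma .
\]
\end{lemma}

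Here and below, derivatives of $f$ at $0$ are taken from the left unless indicated otherwise.

\begin{proof}
We have $P_t'(h)=\nu^t_{\T,h}[|A\cap Q|]$. Thus $|P_t'(h)-\delta(h)|\le C\ep_h(t)$, by Lemma \ref{local} and \eqref{sandwich}. The function
\[
u(z)=(P_{t+1}-P_t)(h+z)-(P_{t+1}-P_t)(h)
\]
is therefore bounded by $C\ep_h(t)$ on $[-1,0]$. It is bounded by $4$ in $|z|<r_{t+1}$, so Lemma \ref{small} gives $|[u]_j|\le C(2/r_{t+1})^j\ep_h(t)^\gamma$. For $r_t=t^{-3d}$ these bounds are summable in $t$, uniformly in $h\le0$, by \eqref{R}. Hence $P_t'$ converges to $\delta$ uniformly with all derivatives. Summation over $t\ge K$ gives the estimate.
\end{proof}

\section{The condensation point of an attractive gas}\label{sec:cond}

\subsection{Droplets}

Let $K$ be a large integer, $L=10K$, and $h\le0$. We put
\[
V=L^d,\qquad R=K^{1/d},\qquad k=K^\al=K/R,\qquad \la=R^{1/40},\qquad s=\lfloor\la^{1/(3d)}\rfloor,
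\]
and $\nu=\nu^K_{\T,h}$. By \eqref{R}, $\pi_0(s)$ and $\ep_0(s)$ tend to $0$ faster than any power of $K$.

A cluster with more than $s$ particles is called a \emph{droplet}. Let $U$ be the union of the droplets and $v=|U|$. Lemma \ref{local} shows that, for all $h'\le0$,
\begin{equation}\label{nodrop}
1\ge Z^s_\T(h')/Z^K_\T(h')=\nu^K_{\T,h'}(v=0)\ge1-V\pi_0(s)\ge1/2 .
\end{equation}
By Lemma \ref{zerofree} the random function
\[
\De(z)=vz+\log Y^s_{\T\setminus\overline U}(z)-\log Y^s_\T(z)
\]
is holomorphic in $|z|\le1/\la$. Given $U$, the remaining particles have the law $\nu^s_{\T\setminus\overline U,h}$. Therefore
\begin{equation}\label{G}
e^{\De(z)}=\frac{\nu[e^{z|A|}\mid U]}{Y^s_\T(z)},\qquad
G(z):=\nu[e^{\De(z)}]=\frac{Y^K_\T(z)}{Y^s_\T(z)},
\end{equation}
and, near $z=0$,
\begin{equation}\label{split}
P_K(h+z)-P_K(h)=V^{-1}\log Y^s_\T(z)+V^{-1}\log G(z).
\end{equation}
The first term on the right is bounded by $1$ in $|z|\le1/\la$.

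We shall use base points $h$ for which
\begin{equation}\label{tail}
\pi_h(t)\le c_0^{-1}\exp\big(-c_0\min\{t/R,\,t^\al\}\big),\qquad t\ge0,
\end{equation}
with a fixed $c_0>0$, on which all constants may now depend. Under \eqref{P} this holds for all $K$ and all $h\le0$.

\begin{lemma}\label{drop}
For large $K$ we have
\begin{equation}\label{coeff}
|[\De]_1|\le Cv,\qquad|[\De]_j|\le Cv\la^j\quad(j\ge2).
\end{equation}
If \eqref{tail} holds, then $\nu[e^{c_1v/R}]\le3/2$, and $|G(z)-1|\le1/2$ for $|z|\le c_2/R$, with constants $c_1,c_2>0$.
\end{lemma}

\begin{proof}
The set $\overline U$ meets at most $3^dv$ cells. So the second bound in \eqref{coeff} follows from Lemma \ref{zerofree}. For the first it suffices to show that
\[
\big|\nu^s_{D,h}[|A|]-\nu^s_{D\setminus Q,h}[|A|]\big|\le C
\]
for all $D$ and $Q$. By Lemma \ref{local} and \eqref{sandwich}, a cell at distance $m$ from $Q$ in the maximum norm contributes at most $C\ep_0(s)+C\pi_0(m)^{1/2}$ to this difference. The sum over the $V$ cells is bounded, by \eqref{R}.

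Now go through the cells one after another, and reveal at each step the clusters which meet the current cell $Q$. By (ii) the unrevealed particles always have a law $\nu^K_{D,h}$. A step reveals $m\le CK$ particles, and it contributes to $v$ only if $m>s$. Hence Lemma \ref{local} gives $\nu[e^{c_1v/R}]\le(1+\eta)^V$, where
\[
\eta=\sum_{s<m\le CK}e^{c_1m/R}\,\pi_h(m-1).
\]
In this range $\pi_h(m-1)$ is bounded both by $\pi_0(s)$ and, thanks to \eqref{tail}, by $Ce^{-cm/R}$. For small $c_1$ we obtain $\eta\le CK\pi_0(s)^{1/2}=o(1/V)$, as required.

Finally, \eqref{coeff} implies
\begin{equation}\label{linear}
|\De(z)-[\De]_1z|\le Cv\la^2|z|^2,\qquad|z|\le1/(2\la).
\end{equation}
As $\la^2\le R$, we get $|\De(z)|\le c_1v/R$ for $|z|\le c_2/R$ and small $c_2$. For these $z$, $|G(z)-1|\le\nu[e^{c_1v/R}]-1\le1/2$.
\end{proof}

\subsection{A positive jet}

The next proposition is the core of the paper.

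\begin{proposition}\label{lower}
Suppose that the gas condenses at $0$. Let $n$ be large, $\rh=n^{1/(d-1)}$, and $K=\lceil(n\log^2n)^{1/\al}\rceil$. If $h\in[-1/\rh,0]$ satisfies \eqref{tail}, then there is an integer $j$ such that
\[
\frac{c\log n}{\log\log n}\le j\le n\qquad\text{and}\qquad\frac{f^{(j)}(h)}{j!}\ge n^{-C}(c\rh)^j.
\]
In particular, $(f^{(j)}(h)/j!)^{1/j}\ge\rh/(\log n)^C$.
\end{proposition}

\begin{proof}
Note that $k\sim n\log^2n$, $\rh\le R\le2\rh\log^2n$, $\rh^d=n\rh=o(K)$, and $V\le n^C$.

\smallskip
\emph{Step 1. The event $E=\{v\le K,\ [\De]_1\ge-kR^{3/5}\}$ satisfies $\nu(E^c)\le Ce^{-ck}$.}

By Lemma \ref{drop}, $\nu(v>K)\le2e^{-c_1k}$. Let $z=-R^{-3/5}$. By \eqref{G} and \eqref{nodrop},
\[
G(z)=\frac{Z^K_\T(h+z)}{Z^s_\T(h+z)}\cdot\frac{Z^s_\T(h)}{Z^K_\T(h)}\le2 .
\]
If $v\le K$ and $[\De]_1<-kR^{3/5}$, then \eqref{linear} gives $\De(z)\ge k-CkR^{-3/20}\ge k/2$. By Markov's inequality this event has probability at most $2e^{-k/2}$.

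\smallskip
\emph{Step 2. The event $E'=\{v\le K,\ [\De]_1\ge cn\rh\}$ satisfies $\nu(E')\ge e^{-Cn}$.}

Let $b=\lfloor\rh\rfloor$ and $\Ga=\Ga_b$, and let $\Ga'$ be the complement of $[-1,b+1)^d$ in $\T$. Let $a\ge2$ be a constant to be chosen, $z=a/\rh$, and $h'=h+z$. Then $(a-1)/\rh\le h'\le a/\rh$. By (iii) and Markov's inequality, the configurations with at most $C_1n\rh$ particles account for at least half of $Z_\Ga(h')$, for a suitable constant $C_1$. The union of such a configuration with a configuration in $\Ga'$ without droplets has $v\le C_1n\rh\le K$. Moreover, emptying the $O(n)$ cells between $\Ga$ and $\Ga'$ gives $Z^s_\T(h')\le e^{Cn}Z^s_\Ga(h')Z^s_{\Ga'}(h')$. Using \eqref{G} and \eqref{nodrop}, we find
\begin{equation}\label{cube}
\nu\big[e^{\De(z)}\mathbf 1_{v\le C_1n\rh}\big]
\ge\frac{Z^s_\T(h)}{Z^K_\T(h)}\cdot\frac{Z_\Ga(h')Z^s_{\Ga'}(h')}{2Z^s_\T(h')}
\ge e^{-Cn}\frac{Z_\Ga(h')}{Z^s_\Ga(h')}.
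\end{equation}
By \eqref{surface} and convexity,
\[
\log Z_\Ga(h')\ge\log Z_\Ga(0)+b^dh'f'(0+)-Cn .
\]
On the other hand, $\nu^s_{\Ga,0}[|A|]\le b^d\delta(0)=b^df'(0-)$ by the FKG inequality. So Lemma \ref{zerofree}, with base point $0$, gives
\[
\log Z^s_\Ga(h')\le\log Z_\Ga(0)+b^dh'f'(0-)+2b^d\la^2h'^2,
\]
and the last term is $o(n)$. Thus the left-hand side of \eqref{cube} is at least $\exp(\ell b^dh'-Cn)$ for large $n$, with $C$ independent of $a$. Since $\ell>0$ and $b^d\sim n\rh$, we can fix $a$ so that this is at least $e^{3n}$.

If $v\le C_1n\rh$, then $\De(z)=[\De]_1z+o(n)\le Cn$, by \eqref{coeff} and \eqref{linear}. The configurations with $[\De]_1z<n$ therefore contribute at most $e^{2n}$ to the left-hand side of \eqref{cube}. The others lie in $E'$, with $c=1/a$, and contribute at most $e^{Cn}\nu(E')$. This proves the claim.

\smallskip
\emph{Step 3. Positivity.} Let $H(z)=n\sum_{j\ge1}(\rh^{2/3}z)^j$. On $E$ we have, for large $n$,
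\[
-[\De]_1\le kR^{3/5}\le[H]_1,\qquad
|[\De]_j|\le CkR\la^j\le CkR^{21j/40}\le[H]_j\quad(j\ge2).
\]
So $H+\De$ has non-negative coefficients on $E$. Hence the same is true of
\[
F:=\nu[e^{H+\De}\mid E]=e^{H+\tilde g},\qquad\text{where }\tilde g=\log\nu[e^\De\mid E].
\]
We may thus bound $[F]_n$ from below by keeping only the event $E'\subseteq E$ and only the linear term of the exponent. By Step 2,
\[
[F]_n\ge\nu(E')\frac{(cn\rh)^n}{n!}\ge(6B)^n,\qquad B=c_3\rh,
\]
with a constant $c_3>0$. Lemma \ref{positive} provides $1\le j\le n$ with $[H]_j+[\tilde g]_j>nB^j$. As $\rh^{2/3}\le B/2$, we conclude that $[\tilde g]_j\ge nB^j/2$.

\smallskip
\emph{Step 4. Return to the pressure.} Let $g=\log G$. We always have $v\le CKV$. So \eqref{coeff} gives $|\De|\le1/4$ in a disk of radius $n^{-C}$. In this disk $|g-\tilde g|\le C\nu(E^c)$. By Step 1,
\[
|[g]_j-[\tilde g]_j|\le Cn^{Cn}e^{-ck}\le1,
\]
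and so $[g]_j\ge nB^j/4$. But $|[g]_j|\le(R/c_2)^j$ by Lemma \ref{drop}. Hence $n/4\le(C\log^2n)^j$, which is the asserted lower bound for $j$. It implies $V^{1/j}\le(\log n)^C$.

For $t\ge K$ the minimum in \eqref{tail} equals $t^\al$, and $n\log t=o(t^\al)$ uniformly in $t\ge K$. So the error in Lemma \ref{approx}, with $r_t=t^{-3d}$, is at most $1$. Together with \eqref{split} this gives
\[
\frac{f^{(j)}(h)}{j!}\ge\frac{B^j}V-\la^j-1\ge\frac{B^j}{2V},
\]
where we used that $B/V^{1/j}\ge4\la$ for large $n$.
\end{proof}

\subsection{The regularity of the pressure}

We can now determine the growth of the jet at the condensation point.

\begin{theorem}\label{main}
Let $f$ be the pressure of an attractive gas which satisfies \eqref{P} and condenses at $0$. Then $f$ is smooth on $(-\infty,0]$, and there are $c,C>0$ such that:
\begin{enumerate}
\item $|f^{(j)}(h)|\le C^jj!^{d/(d-1)}$ for all $j\ge1$ and $h\le0$;
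\item for every large $n$ there is $j\in[cn,n]$ with $f^{(j)}(0)\ge c^jj!^{d/(d-1)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
By \eqref{split} and Lemma \ref{drop}, the sequence $r_t=c_2t^{-1/d}$ is admissible. Lemma \ref{approx}, with a fixed large $K$, yields
\[
\frac{|f^{(j)}(h)|}{j!}\le C^j+C^j\sum_{t\ge1}t^{j/d}e^{-ct^\al}\le\big(Cj^{1/(d-1)}\big)^j,
\]
because $d\al=d-1$. This is (1).

Let $j$ be given by Proposition \ref{lower} for $h=0$. Comparison with (1) shows that $j\ge n/(\log n)^C$. Then $n^{C/j}\le2$ for large $n$, so that $f^{(j)}(0)/j!\ge(c\rh)^j$. A second comparison with (1) gives $j\ge cn$. Since $\rh^j\ge j!^{1/(d-1)}$, (2) follows.
\end{proof}

The conclusion does not depend on the choice of the thermodynamic variable.

\begin{corollary}\label{classes}
In the situation of Theorem \ref{main}, let $\hat f$ be the Taylor series of $f$ at $0$. Let $\varphi$ and $g$ be real analytic germs with $\varphi(0)=0$ and $\varphi'(0)\ne0$, and put $a_n=n!\,[\hat f\circ\varphi+g]_n$. Then
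\begin{equation}\label{limsup}
0<\limsup_{n\to\infty}\big(|a_n|/n!^{d/(d-1)}\big)^{1/n}<\infty .
\end{equation}
For a weight sequence $M$ we have $a\in\La^{\{M\}}$ if and only if $\inf_{n\ge1}M_n^{1/n}/n^{d/(d-1)}>0$. In particular, $a\notin j^\infty\cE^{\{M\}}_0$ whenever $M$ is quasianalytic.
\end{corollary}

\begin{proof}
Suppose first that $\varphi$ is the identity and $g=0$. Then \eqref{limsup} and the sufficiency of the condition are immediate from Theorem \ref{main}. If $a\in\La^{\{M\}}$ and $j$ is as in (2), then
\[
M_n^{1/n}\ge M_j^{1/j}\ge cj^{d/(d-1)}\ge cn^{d/(d-1)}.
\]
This proves necessity, and it shows that $\sum M_n^{-1/n}<\infty$.

In general, $|[u\circ\varphi]_n|\le C^n\max_{1\le j\le n}|[u]_j|$ for every power series $u$ and $n\ge1$, and likewise for $\varphi^{-1}$. So composition with $\varphi$ affects neither the finiteness nor the vanishing of the upper limit in \eqref{limsup}. It also preserves $\La^{\{M\}}$, since $M_j/j!\le M_n^{j/n}/j!\le C^nM_n/n!$ for $j\le n$. Adding $g$ has no effect either.
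\end{proof}

Every germ in a quasianalytic class defined by a weight function or a weight matrix lies in $\cE_0^{\{M\}}$ for some quasianalytic $M$; see \cite[Section 5]{RS}. So these classes are excluded as well.

\section{Non-continuability of the free energy\\ in the Potts and Widom--Rowlinson models}

\subsection{The Potts case}

For real $q\ge1$ and $\be>0$ let
\[
\psi(\be)=\lim_{b\to\infty}b^{-d}\log\sum_\omega(e^\be-1)^{|\omega|}q^{k(\omega)}.
\]
Here $\omega$ runs through the sets of (open) edges of the graph $\Z^d\cap[0,b)^d$, and $k(\omega)$ is the number of components, isolated vertices included. This is the free energy of the random-cluster model, and for integer $q\ge2$ that of the $q$-state Potts model at inverse temperature $\be$. It does not depend on boundary conditions. Let $\be_c$ be the critical point, and let $\Phi^0$ and $\Phi^1$ be the free and the wired infinite volume measure at $\be_c$. Then $\psi'$ jumps at $\be_c$ if and only if $\Phi^0\ne\Phi^1$. For these facts see \cite[Chapter 4]{Grimmett}.

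Put $y=e^{\be_c}-1$ and define $h$ by $e^\be-1=ye^h$. Let $X$ be the set of edges of $\Z^d$, identified with their midpoints. Each of the two phases is the vapour of an attractive gas on $X$.

\smallskip
\emph{The gas of open edges.} Two edges are adjacent if they share a vertex. Let $w(A)=y^{|A|}q^{-r(A)}$, where $r(A)$ is the number of edges in a spanning forest of $A$. Then \eqref{W1} is clear. The ratio in \eqref{W2} is $y$ if $A$ connects the endpoints of the new edge, and $y/q$ otherwise. The measures $\mu_{D,h}$ are the free random-cluster measures, and the pressure $f_0$ satisfies
\begin{equation}\label{f0}
\psi(\be)=\log q+f_0(h).
\end{equation}

\emph{The gas of closed edges.} Two edges are adjacent if they lie on a common unit square. Let $w(A)=y^{-|A|}q^{\kappa(A)}$, where $\kappa(A)$ is the number of finite components left when the edges in $A$ are deleted from $\Z^d$. The ratio in \eqref{W2} is $q/y$ if the endpoints of the new edge are disconnected after its deletion, and $1/y$ otherwise.

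To check \eqref{W1}, recall that a finite set of edges is the edge boundary of a finite set of vertices if and only if it contains an even number of edges of every unit square. Thus $2^{\kappa(A)}$ is the number of subsets of $A$ with this property, and this number is multiplicative over clusters. The measures $\mu_{D,-h}$ are the laws of the closed edges when all edges outside $D$ are open. The pressure $f_1$ satisfies
\begin{equation}\label{f1}
\psi(\be)=d\,(h+\log y)+f_1(-h).
\end{equation}

\begin{theorem}\label{potts}
Let $d=2$ and $q>4$, or let $d\ge3$ and $q$ be sufficiently large. Then $\psi$ is smooth on $(0,\be_c]$ and on $[\be_c,\infty)$, and each of the sequences $a_n=\psi^{(n)}(\be_c\pm)$ satisfies the conclusions of Corollary \ref{classes}. In particular \eqref{intro} holds, and neither branch of $\psi$ has an analytic or quasianalytic continuation through $\be_c$.
\end{theorem}

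\begin{proof}
By \eqref{f0}, \eqref{f1}, and Corollary \ref{classes}, it suffices to know that $\Phi^0\ne\Phi^1$ and that both gases satisfy \eqref{P}. By (iii), $\pi_0$ is computed under $\Phi^0$ for the first gas and under $\Phi^1$ for the second.

Let $d=2$ and $q>4$. By \cite{DGHMT}, $\Phi^0\ne\Phi^1$, and under $\Phi^0$ the origin is connected to distance $m$ with probability at most $Ce^{-cm}$. A connected set of $t$ edges has diameter at least $ct^{1/2}$, so the first gas satisfies \eqref{P}. The clusters of the second gas are the open clusters of the dual configuration. Since $\be_c$ is the self-dual point \cite{BDC}, the dual of $\Phi^1$ is $\Phi^0$, and \eqref{P} follows again.

For large $q$ we use Pirogov--Sinai theory \cite{LMMRS}; see also \cite[Section 7.5]{Grimmett} and \cite{BCT}. It gives $\Phi^0\ne\Phi^1$ and the Peierls estimate for contours, that is, for the connected hypersurfaces which separate ordered from disordered regions: under either measure, a given edge lies on or inside a contour of size at least $m$ with probability at most $Ce^{-cm}$. A cluster of $t$ open edges under $\Phi^0$, or of $t$ closed edges under $\Phi^1$, is enclosed by one contour. By the isoperimetric inequality this contour has size at least $ct^\al$. Hence \eqref{P} holds.
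\end{proof}

On the high temperature side, analytic continuation can be ruled out without any estimate of surface order. We use the following inequality of Hutchcroft \cite{Hutchcroft}. Let $\Phi$ be a random-cluster measure with $q\ge1$ on a finite graph, let $N_x$ be the number of vertices in the component of $x$, and let $\chi=\max_x\Phi[N_x]$. Then, with an absolute constant $c>0$,
\begin{equation}\label{hut}
\sum_e\operatorname{Cov}_\Phi\big(\mathbf 1_{N_x\ge m},\mathbf 1_{e\text{ open}}\big)\ge\Big(\frac{cm}\chi-1\Big)\Phi(N_x\ge m),\qquad m\ge1.
\end{equation}

\begin{theorem}\label{general}
Let $d\ge2$ and $q\ge1$. Suppose that $\psi'$ jumps at $\be_c$ and that $\Phi^0(0\leftrightarrow x)$ decays faster than any power of $|x|$. Then $\psi$ is smooth on $(0,\be_c]$, and this branch has no analytic continuation through $\be_c$.
\end{theorem}

\begin{proof}
The gas of open edges condenses at $0$ and satisfies \eqref{R}, so smoothness follows from Lemma \ref{approx}. For $\Phi=\mu_{D,h}$ with $h\le0$ we have $\chi\le C$, and the left-hand side of \eqref{hut} is the derivative of $\Phi(N_x\ge m)$ with respect to $h$. Integration from $h$ to $0$ gives $\pi_h(t)\le Ce^{-c|h|t}$ for $-1\le h\le0$.

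Hence $h=-1/\rh$ satisfies \eqref{tail} in the setting of Proposition \ref{lower}, with $c_0$ independent of $n$. It follows that
\[
\sup_{j\ge1}\big|f_0^{(j)}(-1/\rh)/j!\big|^{1/j}\to\infty\qquad\text{as }n\to\infty .
\]
If $f_0|_{(-\infty,0]}$ had an analytic continuation through $0$, these suprema would be bounded.
\end{proof}

\subsection{The Widom--Rowlinson case}

Let $X=\R^d$ and let $\mathbb B$ be the Euclidean ball of radius $1/2$ about $0$. The fluid of Widom and Rowlinson \cite{WR} at inverse temperature $\be$ is given by
\[
w(A)=\be^{|A|}\exp\big(-\be\operatorname{vol}(A+\mathbb B)\big),
\]
and $h$ is an affine function of the chemical potential. Evidently \eqref{W1} and \eqref{W2} hold, and the ratio in \eqref{W2} is at most $\be$. By Ruelle's theorem \cite{Ruelle} (see also \cite{CCK}), the fluid condenses at $0$ if $\be$ is large.

\begin{theorem}\label{WR}
For $d\ge2$ and sufficiently large $\be$, the pressure of the Widom--Rowlinson fluid satisfies the conclusions of Theorem \ref{main} and Corollary \ref{classes}. In particular, the pressure of the vapour has no analytic or quasianalytic continuation through the condensation point.
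\end{theorem}

\begin{proof}
We must verify \eqref{P}, and we use the representation of \cite{CCK}. Take independent Poisson processes of intensity $\be$, a red one in $D$ and a blue one in $\R^d$. Condition on the absence of red--blue pairs at distance at most $1/2$. The red particles then have the law $\mu_{D,0}$.

Join particles at distance at most $1/2$, and let $N$ be the number of components contained in $D$. The process of all particles, without colours, has a density proportional to $2^N$ with respect to the Poisson process of intensity $\be$. Adding a point lowers $N$ by at most a dimensional constant. So this process dominates a Poisson process of intensity $c\be$, by \cite{GK}. Tile $\R^d$ with boxes of side $1/(4d)$. Then $m$ given boxes are all empty with probability at most $e^{-c\be m}$. Here and in the next paragraph $c$ and $C$ depend only on $d$.

Particles in touching boxes have the same colour. Hence each red particle lies in a finite $*$-connected component of occupied boxes. The exterior boundary of this component is a $*$-connected set of empty boxes \cite{Timar}. Among the boundaries which arise from the particles of $A_Q$, take the outermost ones, and let $\Sigma$ be their union, consisting of $m$ boxes. If two particles of $A_Q$ are adjacent, or both lie in $Q$, then their outermost boundaries coincide or are within distance $C$ of each other. So $\Sigma$ is connected by steps of length at most $C$, and it lies within distance $Cm$ of $Q$. For given $m$ there are thus at most $e^{Cm}$ possibilities for $\Sigma$. Each of them encloses a volume of at most $Cm^{1/\al}$.

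Fix a large $\be$ and then a small $a>0$. By the above, $m\ge at^\al$ has probability at most $Ce^{-at^\al}$. If $m<at^\al$, the enclosed volume is at most $t/(7\be)$. The red process is dominated by a Poisson process of intensity $\be$, so a given region of this volume contains more than $t$ red particles with probability at most $e^{-t}$. Altogether
\[
\pi_0(t)\le Ce^{-at^\al}+e^{Ct^\al-t},
\]
which implies \eqref{P}.
\end{proof}

\end{document}
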